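\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\kk}{\mathbf k}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Optimal degree bounds in Fano geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a sharp form of the Ran--Clemens bound for the anticanonical degree of a log-terminal Fano variety with Picard number 1, and describe the varieties attaining it. We also show that an $\epsilon$-lc Fano $n$-fold of any Picard number has degree at most $(C/\epsilon)^{2^n-n-1}$, with $C$ independent of the dimension. This is optimal up to the value of $C$.
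\end{abstract}
\maketitle

\section{Introduction}

\subsection{Fano varieties}

We ask how large the degree of a singular Fano variety can be. Throughout, a \emph{Fano variety} is a complex projective variety $X$ of dimension $n$, with log-terminal (klt) singularities and $-K_X$ ample.

\begin{definition}
Following \cite{RC}, $X$ is \emph{unipolar} if it is $\Q$-factorial and every Weil divisor is numerically equivalent to an integer multiple of one ample Weil divisor $D$. We then use three numbers:

i) the \emph{Weil index} $i$, given by $-K_X\equiv iD$;

ii) a positive integer $t$ such that $tD$ is Cartier;

iii) the supremum $g\geq1$ of $e\deg f$, over all finite covers $f:\tilde X\to X$ that are \'etale in codimension one and all $e$ such that $f^*D\sim e\tilde D$ for a Weil divisor $\tilde D$.
\end{definition}

\subsection{Earlier bounds}

Let $\lambda_1\geq\dots\geq\lambda_n$ be the Harder--Narasimhan slopes of $T_X$, scaled to have sum $1$. For unipolar $X$ with $1$-canonical singularities, the theorem of Ran and Clemens \cite{RC} reads
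\[
(-K_X)^n\leq\max\{2/\lambda_n,\,i\}^n,\qquad i\leq t(n+1).
\]
It also asserts that $1/\lambda_n\leq i$, which would give the bound $(2t(n+1))^n$. But $1/\lambda_n\geq n$ always, and integrality yields only $1/\lambda_n\leq ni$. Bie and Yu \cite[\S3]{BY}, extending an argument of Lyu and Zhang \cite{LZ}, proved
\[
(-K_X)^n\leq(1+1/n)^n/\lambda_1\cdots\lambda_n .
\]
This gives $(n+1)^n$ when $T_X$ is semistable, and $(t(n+1)^2)^n$ in general.

By Birkar's theorem \cite{Bi}, the degree is also bounded in terms of $n$ and $\epsilon$ when $X$ is $\epsilon$-lc, that is, when all log discrepancies are at least $\epsilon$. Bie, Du and Yu \cite{BDY} proved a bound $C_n\epsilon^{-(2^n-n-1)}$ with optimal exponent. Their $C_n$ comes from Birkar's theorem and is not explicit. See \cite{BDY,JZZ} for explicit bounds in dimension at most four, and \cite{Zo} for toric varieties.

\subsection{The theorems}

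\begin{theorem}\label{A}
Let $X$ be a unipolar Fano variety. Write
\[
i-1=(r-1)t+b,\qquad 1\leq b\leq t,\qquad m=n+1-r .
\]

i) We have $m\geq0$ and, with $0^0=1$,
\[
g\cdot(-K_X)^n\leq\frac{i^n\,m^m}{b\,t^{r-1}} .
\]

ii) If equality holds, then $X$ has a finite cover, \'etale in codimension one, by the weighted projective space $\PP(1^m,mb,(mt)^{r-1})$, or by $\PP^n$ if $r=0$. (Exponents denote repeated weights.)

iii) Equality occurs, with $g=m^3$, whenever $m\geq3$ is odd and $b$ divides $t$.
\end{theorem}

\begin{corollary}\label{cor}
Let $V(n,t)$ be the largest degree of a unipolar Fano $n$-fold with $tD$ Cartier. For fixed $t$,
\[
V(n,t)^{1/n}\sim\frac{t\,n^2}{\mathrm e\log n}\qquad(n\to\infty).
\]
For fixed $n\geq2$, $V(n,t)$ has order $t^{n-1}$. In particular the bound $(2t(n+1))^n$ fails for large $n$, already for quotient singularities.
\end{corollary}

The second theorem dispenses with $i$, $t$, the slopes, $\Q$-factoriality and the hypothesis on the Picard number.

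\begin{theorem}\label{B}
Put $C=2^{2^{20}}$. Every $\epsilon$-lc Fano variety of dimension $n\geq2$ satisfies
\[
(-K_X)^n\leq(C/\epsilon)^{2^n-n-1}.
\]
With $C=1$ this fails for every $n\geq2$ and every $\epsilon=1/q$, $q$ a positive integer. The largest degree of a canonical Fano $n$-fold lies between $2^{2^{n-1}}$ and $2^{2^{n+20}}$.
\end{theorem}

Without the factor $g$, Theorem \ref{A} is shown to be sharp only up to the factor $m^3$. We do not find the best value of $C$. Nor do we settle the conjecture that a \emph{smooth} unipolar variety has degree at most $(n+1)^n$.

Theorem \ref{A} is proved in \S\S\ref{slopes}--\ref{proofA}, by running the jet argument of \cite{LZ,BY} on the cone over $X$ and along the leaves of a foliation of that cone. Theorem \ref{B} occupies \S\S\ref{fib}--\ref{end}, and its plan can be read first in \S\ref{end}. It does not use Birkar's theorem. Descent by the canonical bundle formula, and the use of a finite map and its Newton polygons to compare discrepancies, appear in \cite{BDY}. Diophantine approximation is the classical tool in the toric case; see \cite{Am2}. The new steps are Lemmas \ref{small} and \ref{coord}, which make the loss in relative dimension $r$ only exponential in a power of $r$.

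\section{Two tools}

We write $a(E,B)$ for the log discrepancy of a divisorial valuation $E$ with respect to a $\Q$-divisor $B$, which may have negative coefficients. We use multiplier ideals and vanishing theorems as in \cite{La}.

\smallskip
(E) \emph{Extension} (see \cite[\S9.5]{La}). Let $W$ be smooth and projective over an affine variety, and let $S$ be a smooth, possibly disconnected, divisor. Let $\Xi\geq0$ be a $\Q$-divisor with no component in $S$. If $\LL-(K_W+S+\Xi)$ is ample, then every section of $\OO_S(\LL)\otimes\mathcal J(\Xi|_S)$ extends to a section of $\OO_W(\LL)$.

\smallskip
(F) \emph{Canonical bundle formula} \cite[Theorem 0.2]{Am1}. Let $f:W\to Y$ be a surjection of normal projective varieties with connected fibres, with $W$ smooth. Let $B$ be a simple normal crossing $\Q$-divisor with $K_W+B\sim_\Q f^*G$. Assume that the horizontal coefficients of $B$ are less than $1$ and that $f_*\OO(\lceil-B\rceil)$ has rank one. For a divisor $P$ over $Y$ put
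\[
b(P,B)=\min\{a(E,B)/e:\ \ord_E|_{\C(Y)}=e\ord_P,\ e\geq1\}.
\]
On every sufficiently high smooth model $\hat Y$ of $Y$, the divisor $\Theta=\sum(1-b(P,B))P$ has two properties: $G-K_{\hat Y}-\Theta$ is nef, and $b(P,B)=a(P,\Theta)$ for all $P$ over $\hat Y$.

\section{Slopes of the Atiyah extension}\label{slopes}

Let $X$ be Fano, with $-K_X\equiv iD$ for a $\Q$-Cartier Weil divisor $D$. Let $U$ be the $\C^*$-bundle over the smooth locus of $X$ whose ring of functions is
\[
R=\bigoplus\nolimits_k H^0(X,kD).
\]
The invariant vector fields on $U$ form the Atiyah extension
\[
0\to\OO\to\E\to T_X\to0,
\]
which is the sheaf of first-order operators on $\OO(D)$ used in \cite{RC}. We ignore subsets of codimension two. The slope of a sheaf is $c_1\cdot D^{n-1}/(\mathrm{rank}\cdot D^n)$. Let $\nu_0\geq\dots\geq\nu_n$ be the Harder--Narasimhan slopes of $\E$, repeated according to rank. Their sum is $i$.

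\begin{lemma}[cf.\ \cite{RC}]\label{pos}
If $X$ is unipolar, then $\nu_n>0$.
\end{lemma}

\begin{proof}
A torsion-free quotient of $T_X$ of rank $p>0$ and degree $\leq0$ gives a rank one sheaf of reflexive $p$-forms whose class is ample or torsion. The first case contradicts Bogomolov--Sommese vanishing \cite[Theorem 7.2]{GKKP}. The second gives a reflexive $p$-form on a cyclic cover which is again Fano, contradicting \cite[Theorem 5.1]{GKKP}. Hence a torsion-free quotient of $\E$ of degree $\leq0$ receives $\OO$ isomorphically. This splits the extension, which is impossible because $D$ has positive degree on complete curves in the smooth locus.
\end{proof}

Assume from now on that $\nu_n>0$. Let $\F$ be a term of the Harder--Narasimhan filtration of $\E$, of rank $e$. The bracket $\bigwedge^2\F\to\E/\F$ vanishes by comparison of slopes, so $\F$ is a foliation of $U$. Take the germ of its leaf through a very general point $u$, with coordinates $y_0,\dots,y_{e-1}$ adapted to the filtration at $u$. Give $y^\alpha$ the weight $\nu\cdot\alpha$. The \emph{leading exponent} of a power series is found by taking its terms of lowest degree, among these the terms of highest weight, and among these the lexicographically first.

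\begin{lemma}\label{jets}
Let $f_1,\dots,f_N\in R$ be homogeneous and linearly independent on the leaf. Let $S$ be the set of the $N$ leading exponents of their span. Then
\[
\sum\nolimits_{\alpha\in S}\nu\cdot\alpha\leq\sum\nolimits_j\deg f_j .
\]
\end{lemma}

\begin{proof}
The sheaf of jets along $\F$ of a large fixed order is $\C^*$-equivariant, so it descends to $X$. The jets of the $f_j$ embed $\bigoplus\OO(-(\deg f_j)D)$ in it. Filter it by order of vanishing, with quotients $\mathrm{Sym}^l\F^*$, and refine by the Harder--Narasimhan filtrations of these. Tensor products preserve semistability. So each resulting quotient is spanned at $u$ by the monomials of one degree and one weight $c$, and is semistable of slope $-c$. The subsheaf induced in it has slope $\leq-c$, and its rank is the number of these monomials with exponent in $S$. Now add the degrees.
\end{proof}

\begin{lemma}\label{cone}
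We have $D^n\,\nu_0\cdots\nu_n\leq1$. If $tD$ is Cartier, then $\nu_0\leq t$.
\end{lemma}

\begin{proof}
Suppose that $R_{\leq k}$ restricts on the leaf to a space of dimension at least $(v-o(1))k^e/e!$. We can then choose the $f_j$ with $\deg f_j\leq(1+o(1))(e!\,j/v)^{1/e}$. The $j$-th smallest value of $\nu\cdot\alpha$ is asymptotic to $(e!\,j\,\nu_0\cdots\nu_{e-1})^{1/e}$. So Lemma \ref{jets} gives
\[
v\,\nu_0\cdots\nu_{e-1}\leq1 .
\]
For $\F=\E$ we have $v=D^n$, which is the first assertion.

For the second, let $\F$ be the first term of the filtration. It suffices to show that we may take $v=t^{-e}$. Every subvariety of $X$ has degree $\geq1$ with respect to $tD$. If $\F$ does not contain the Euler field, the image of the leaf in $X$ has Zariski closure of dimension $\geq e$. Then the sections of $ltD$ alone give $(1-o(1))l^e/e!$ independent functions. If $\F$ contains the Euler field, they give $(1-o(1))l^{e-1}/(e-1)!$ functions. In that case different degrees are independent on the leaf, and we sum over $l$.
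\end{proof}

\section{The unipolar bound}\label{proofA}

\subsection{The inequality}

Let $f^*D\sim e\tilde D$ be as in the definition of $g$. The Atiyah extension of $(\tilde X,\tilde D)$ is $f^*\E$, with slopes $e\nu_j$, and $\tilde D^n=\deg f\cdot D^n/e^n$. By Lemmas \ref{pos} and \ref{cone}, $g$ is finite and
\begin{equation}\label{g}
g\,D^n\,\nu_0\cdots\nu_n\leq1 .
\end{equation}
Also $i\leq t(n+1)$, so $m\geq0$.

Let $P$ be the polygon whose value at $k$ is the sum of the $k$ smallest $\nu_j$. At each vertex with $k>0$, $P(k)$ is a positive integer, and $P(k)\geq i-t(n+1-k)$. Let $P'$ be the convex polygon formed in the same way from the numbers $\nu'_j$ consisting of $1/m$ taken $m$ times and, if $r>0$, of $b$ once and $t$ taken $r-1$ times. Then $P\geq P'$ at the vertices of $P$, hence everywhere. Summation by parts gives
\[
\sum\log(\nu'_j/\nu_j)\leq\sum(\nu'_j-\nu_j)/\nu_j\leq0 .
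\]
Thus $\prod\nu_j\geq b\,t^{r-1}/m^m$, with equality only if $\nu=\nu'$. With \eqref{g}, this proves i).

\subsection{The case of equality}

Replace $(X,D)$ by a cover attaining $g$, and rescale $i$ and $\nu$ accordingly. Then $D^n\prod\nu_j=1$. Moreover $K_X\sim-iD$, since otherwise a cyclic cover would increase $g$. So $U$ has a nowhere vanishing top form $\omega$ of degree $i$. For ii) we must show that $R$ is a polynomial ring with weights $\nu_j$.

Let $Z$ be a log resolution of $\operatorname{Proj}R[x_0]$ and $H$ the pull-back of $\{x_0=0\}$. Then $H^0(Z,kH)=R_{\leq k}$. Take $\F=\E$, and let $\Delta$ be the Okounkov body \cite{LM} of $H$ for leading exponents at $u$. It has the same volume as the simplex $\{\alpha\geq0:\nu\cdot\alpha\leq1\}$. By Lemma \ref{jets}, the mean of $\nu\cdot\alpha$ on $\Delta$ is at most $(n+1)/(n+2)$, which is its mean on the simplex. Hence $\Delta$ is this simplex.

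Fix rational numbers $k_j$ slightly larger than $i+\nu_j$. Let $\alpha_j$ be the exponent of $y_j\cdot y_0\cdots y_n$, so that $\alpha_j$ is interior to $k_j\Delta$. For small $\eta>0$ and large $l$, choose finitely many sections $s$ of $l(1-\eta)k_jH$ whose leading exponents have $l\alpha_j$ in the interior of their convex hull. Choose positive integer weights $w$ for the coordinates, the same for all $j$, such that the initial form of each $s$ is its leading monomial.

Let $S$ be the divisor over $Z\times\mathbb A^1_z$ with weights $(w,1)$ at $(u,0)$. The functions $\bar y_a=y_a/z^{w_a}$ are coordinates on $S$, and the sections $z^{-w(s)}s$ restrict to monomials $\bar s$. By the convex hull condition, the form $\bar y_j\,d\bar y_0\cdots d\bar y_n$ is square integrable against $(\sum|\bar s|^2)^{-1/l}$. Apply (E) on a log resolution. Here $\Xi$ consists of $1/l$ times a general member of this linear system, the fractional parts, and a small divisor which makes the remaining $\eta k_jH$ ample. The form extends to an element of $H^0(K_Z+\lceil k_jH\rceil)\otimes\C[z^{\pm1}]$. One of its coefficients has initial form $y_j\,dy_0\cdots dy_n$ and degree $<k_j$.

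Dividing by $\omega$ gives elements of $R_{\leq\nu_j}$ with independent differentials at $u$. Choose homogeneous components $f_j$ of them with $df_0\wedge\dots\wedge df_n\neq0$. The ratio of this form to $\omega$ lies in $R$ and has degree $\sum\deg f_j-i\leq0$. So it is constant, $\deg f_j=\nu_j$, and $U\to\mathbb A^{n+1}$ is \'etale. The map is birational, because the Hilbert functions of $R$ and $\C[f]$ have the same leading growth. It is therefore an open immersion. Its complement contains no divisor, since the units of $R$ are constant. Hence $R=\C[f]$.

\subsection{Examples}

Let $m\geq3$ be odd. Let $G\subset GL_m$ be the Heisenberg group, generated by a cyclic permutation of the coordinates and by $\mathrm{diag}(1,\zeta_m,\dots,\zeta_m^{m-1})$. It has order $m^3$ and exponent $m$. Its centre and its commutator subgroup both equal $\mu_m$. Put $(b_1,\dots,b_r)=(b,t,\dots,t)$ and
\[
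X=\PP(1^m,mb_1,\dots,mb_r)/G,
\]
with $G$ acting on the first $m$ variables. The centre acts trivially. Other elements have eigenspaces of dimension at most $m/3$ in $\C^m$. So the quotient map has degree $m^2$ and is \'etale in codimension one.

A semi-invariant polynomial is fixed by $\mu_m$, so its degree is divisible by $m$. Thus $X$ is unipolar, with $D$ given by the invariant $\sum x_a^m$, and $i=1+\sum b_j$. Suppose that $(\gamma,\zeta)\in G\times\C^*$ fixes a nonzero vector. Then $\zeta^m=1$ or some $\zeta^{mb_j}=1$. So $tD$ is Cartier when $b$ divides $t$. Finally
\[
D^n=m^{m-3}/b_1\cdots b_r,\qquad g\geq m^2\cdot m,
\]
which proves iii).

For Corollary \ref{cor}, parts i) and iii) give
\[
\max_{m\geq3\text{ odd}}\frac{(rt+1)^nm^{m-3}}{t^r}\leq V(n,t)\leq t\max_r\frac{(rt+1)^nm^m}{t^r}.
\]
For $r=\rho n$ and $t$ fixed, the $n$-th root of either term is asymptotic to
\[
(\rho n+1/t)\,\bigl(tn(1-\rho)\bigr)^{1-\rho}.
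\]
This is largest for $\rho\sim1/\log n$, where it is asymptotic to $tn^2/(\mathrm e\log n)$. For fixed $n$, the bound in i) is $O(t^{n-1})$, and $\PP(1^n,t)$ has degree $(n+t)^n/t$.

\section{A fibration with small fibres}\label{fib}

From here on $X$ is any Fano variety and $A=-K_X$. A \emph{boundary} is an effective $\Q$-divisor that is $\Q$-linearly equivalent to $A$. We write $G\preceq H$ if $H-G$ is $\Q$-linearly equivalent to an effective divisor.

A \emph{fibration} is a dominant rational map $X\dashrightarrow Y$ whose general fibre is irreducible and of positive dimension. The base may be a point. Let $V$ be the closure of a very general fibre, $d$ its dimension and $L$ its normalization. Then $L$ is a fibre of the normalized graph. Restricting the discrepancies of the graph gives
\[
K_L=-A|_L+\Lambda,\qquad N:=\lceil\Lambda\rceil\geq0 .
\]
Let $\theta(V)$ be the infimum of the $\theta$ for which $V$ is a component of the non-klt locus of some effective $\Gamma\sim_\Q\theta A$. Put $\theta(X)=0$.

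For very general $x\in V$, let $\Bs_s(x)$ be the intersection of the effective divisors $\Gamma\sim_\Q A|_V$ with $\mult_x\Gamma>s$. The successive minima of Ambro and Ito \cite{AI} are
\[
\tau_j=\inf\{s:\dim_x\Bs_s(x)\geq j\},\qquad 1\leq j\leq d .
\]
Here $\tau_1$ is the Seshadri constant, and $T(V):=\tau_d$ is the supremum of the multiplicities at $x$. Normalization changes neither. By \cite[\S3]{AI},
\begin{gather}
\tau_1\cdots\tau_d\leq A^d\cdot V\leq d!\,\tau_1\cdots\tau_d,\label{mink}\\
\mult_Z\Gamma\geq\mult_x\Gamma-s\quad\text{for each component $Z\ni x$ of }\Bs_s(x).\label{diff}
\end{gather}
The second statement comes from the differentiation method of \cite{EKL}. That a gap between minima produces a fibration is an idea going back to Nakamaye and to Hwang and Keum.

\begin{lemma}\label{gap}
If $\tau_{e+1}>2^{2d^2}\tau_e$, there is a fibration whose very general fibre $Z$ has dimension $e$ and satisfies
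\[
T(Z)\leq2^dd!\,\tau_e,\qquad\theta(Z)\leq\theta(V)+2d/\tau_{e+1}.
\]
\end{lemma}

\begin{proof}
Put $s=2\tau_e$ and $s'=\frac34\tau_{e+1}$. Both $\Bs_s(x)$ and $\Bs_{s'}(x)$ have dimension $e$ at $x$. Let $Z$ be a common component of that dimension through $x$. By \eqref{diff}, multiplicity $>s'$ at $x$ forces multiplicity $>s'-s>s$ along $Z$. So $\Bs_s(y)\subset\Bs_{s'}(x)$ for very general $y\in Z$, and $\Bs_s(y)$ equals $Z$ near $y$. Hence $Z=Z(x)$ is unique and $Z(y)=Z(x)$. Being canonical, $x\mapsto Z(x)$ defines a rational map from $X$ to a Chow variety, with fibres $Z(x)$.

For $j=d,\dots,e+1$ choose in turn a general $\Gamma_j\sim_\Q A|_V$ with $\mult_x\Gamma_j>\frac34\tau_j$. These divisors meet properly at $x$, and $\mult_Z\Gamma_j\geq\tau_j/2$. The refined B\'ezout theorem \cite[12.3]{Fu} and \eqref{mink} give
\[
A^e\cdot Z\leq2^dd!\,\tau_1\cdots\tau_e .
\]
Restricting divisors to $Z$ shows that its $j$-th minimum is at least $\tau_j$. Now \eqref{mink} for $Z$ gives the bound on $T(Z)$.

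Let $\Gamma$ have $V$ as a component of its non-klt locus. Scale it down to be log canonical at the generic point of $V$, and then choose $x$. Fix a rational $\mu$ between $\tau_{e+1}/2$ and $s'-s$. For large divisible $l$, consider the sections of $lA$ whose restrictions to $V$ vanish to order $l\mu$ along $Z$. They cut out $Z$ near its generic point. Let $G$ be a general one. For small $\eta>0$, the divisor
\[
\Gamma'=(1-\eta)\Gamma+\frac d{l\mu}G
\]
is klt off $Z$ near that point.

On a log resolution of $\Gamma$, take a divisor $\{z_0=0\}$ of log discrepancy zero which dominates $V$. Let $z_1,\dots,z_{d-e}$ cut out $Z$ in $V$. The monomial valuation in the $z_j$ with weights $(l\mu,1,\dots,1)$ has log discrepancy at most $O(\eta)+(d-e)-d<0$ for $\Gamma'$. (If $V=X$, omit $\Gamma$ and $z_0$.) So $Z$ is a component of the non-klt locus of $\Gamma'$.
\end{proof}

The next lemma is subadjunction with rounding, in the spirit of \cite[\S4]{HMX}.

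\begin{lemma}\label{adj}
For every integer $k$ and rational $\theta>\theta(V)$, we have $\Lambda+\{-k\Lambda\}\preceq\theta A|_L$.
\end{lemma}

\begin{proof}
We may assume $V\neq X$. By the usual tie-breaking, there is $\Gamma\sim_\Q\theta'A$, with $\theta'<\theta$, which at the generic point of $V$ is log canonical with a unique place $S$ of log discrepancy zero, centred on $V$. Choose a Weil divisor $G\sim kK_X$ not containing $V$. On a log resolution $\pi:W\to X$ write $\pi^*(K_X+\Gamma)=K_W+S+B$. By relative Kawamata--Viehweg vanishing, the restriction
\begin{equation}\label{onto}
\pi_*\OO_W(\lceil\pi^*G-B\rceil)\to\pi_*\OO_S(\lceil\pi^*G-B\rceil)
\end{equation}
is onto. Its source lies in $\OO_X(G)$. At the generic point of $V$, this shows that $S\to L$ and $B|_S$ satisfy the hypotheses of (F). Hence
\[
\theta'A|_L\sim_\Q\Lambda+\sum\nolimits_P(1-b(P))P+(\text{push-forward of a nef divisor}).
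\]
It remains to show that $1-b(P)\geq\{c\}$, where $c$ is the coefficient of $P$ in $G|_L$. Indeed $\{c\}$ is the coefficient of $P$ in $\{-k\Lambda\}$.

Localize $X$ at the image of $P$. Take a rational function $\phi$ on $L$ with order $-\lfloor c\rfloor-1$ along $P$, and with large order along the other divisors having the same image. If $1-b(P)<\{c\}$, then $\phi$ is a section of the target of \eqref{onto}. It therefore lifts to $\OO_X(G)$. This forces $\ord_P\phi+c\geq0$, a contradiction.
\end{proof}

\begin{lemma}\label{small}
There is a fibration, with fibres of some dimension $r\geq1$, such that:

i) $h^0(L,N)=1$ and $T(V)\leq2^{2r^3}$;

ii) there are an ample $\Q$-divisor $H$ and a Weil divisor $M$ on $L$, with $|M|$ defining a generically finite map, such that
\[
M\preceq H,\qquad N\preceq H,\qquad H^r\leq\delta:=2^{2r^4}.
\]
The divisors $H$ and $M$ are restrictions of divisors on the graph.
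\end{lemma}

\begin{proof}
Start with $V=X$ and apply Lemma \ref{gap} as long as possible. The condition $\theta(V)T(V)<1$ persists, because $(2d+1)2^dd!<2^{2d^2}$ for $d\geq2$. At the end $\tau_{j+1}\leq2^{2r^2}\tau_j$ for all $j$. Fix a rational $\theta$ with $\theta(V)<\theta<1/T(V)$. By Lemma \ref{adj}, $N\preceq\theta A$. So no member of $|N|$ passes through $x$, and $h^0(N)=1$.

Let $k=\lfloor(r+1)/\tau_1\rfloor+1$ and $M=K_L+\lceil k(\Lambda-K_L)\rceil$. Since $k\tau_1>r+1$, Kawamata--Viehweg vanishing on a resolution shows that $|M|$ separates tangent vectors at $x$. By Lemma \ref{adj},
\[
M=(k-1)A+\Lambda+\{-k\Lambda\}\preceq H:=(k-1+\theta)A .
\]
As $k-1+\theta\leq(r+2)/\tau_1$, \eqref{mink} gives $H^r\leq(r+2)^rr!\,2^{r^3(r-1)}\leq\delta$. If $k$ were $1$, then $M=N$ would move. So $\tau_1\leq r+1$, which gives the bound on $T(V)$.
\end{proof}

\section{Monomial coordinates}

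Let $o$ be a point of a smooth affine curve, which we shrink freely. Let $z$ be a parameter at $o$ and $\kk$ the function field. Let $L$ be a normal, geometrically integral, projective $\kk$-variety of dimension $r$, with divisors $H$, $M$ and $N\geq0$ as in Lemma \ref{small}~ii).

Let $\omega$ be a rational $\ell$-canonical form of $\kk(L)$ over $\C$, and put $a(E)=1+\ord_E(\omega)/\ell$. We assume that
\begin{equation}\label{hyp}
\dv\omega\leq\ell N\text{ on }L,\qquad a(E)>0\text{ for all $E$ dominating the curve}.
\end{equation}
For $E$ over $o$ put $e(E)=\ord_Ez$, and let $\mu$ be the minimum of $a(E)/e(E)$. It is attained on any log resolution.

\begin{lemma}\label{coord}
Put $j_0=2^{6r^5}$. After replacing $M$ by an effective divisor with the same properties, there are a divisor $E$ with $a(E)/e(E)=\mu$ and algebraically independent $f_1,\dots,f_r\in H^0(L,j_0M)$ such that $\ord_E$ is monomial on $\kk[f_1,\dots,f_r]$.
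\end{lemma}

\begin{proof}
\emph{Step 1: isolating $E$.} Take a smooth model $W$, projective over the curve, whose generic fibre dominates $L$ and on which a basis of $H^0(M)$ defines a morphism. Let $P$ be a general hyperplane section for that morphism. Replace $M$ by the image of $P$ on $L$. Write $P\sim_\Q A_0+F$ with $A_0$ ample and $F\geq0$. We may assume that all divisors in sight have simple normal crossings.

Perturb the coefficients of $F$ along the fibre $W_o$. Then, for small $\eta>0$ and suitable $c$, the divisor
\[
\Delta=-\tfrac1\ell\dv\omega+\eta F+cW_o
\]
has coefficient $1$ along one component $E$ of $W_o$, and all its other coefficients are smaller. Moreover $a(E)/e(E)=\mu$, and $P-(K_W+\Delta)$ is ample.

Adjoin $s=z^{1/e(E)}$, resolve, and pull $\Delta$ back crepantly. Add a small exceptional divisor to restore ampleness. We keep the names $W,P,\Delta$. Now $\Delta=S+\Delta_1$, where $\Delta_1$ has coefficients $<1$. The components $S_a$ of $S$ are the divisors over $E$. They are disjoint and Galois conjugate, and $s$ vanishes simply along each.

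\emph{Step 2: reductions of sections.} Let $\mathcal H_j$ consist of the sections of $jP$ on the generic fibre, viewed as functions, which have no pole along $S$. The orders of such a function along the components of the special fibre are bounded below. To see this, intersect its divisor with each component and with $r-1$ ample divisors, and use that the resulting intersection matrix has only the multiples of the fibre in its kernel. So $\mathcal H_j$ is a lattice over the local ring of the curve. Its images $R_{j,a}\subset\C(S_a)$ therefore satisfy
\begin{equation}\label{lower}
\sum\nolimits_a\dim R_{j,a}\geq\operatorname{rank}\mathcal H_j\geq j^r/r!.
\end{equation}
Let $p(j)$ be the transcendence degree of the field generated by $R_{j,a}$. It does not depend on $a$. Put $\lambda=\delta^3$. We claim that $p(j)<r$ implies $p(\lambda j)>p(j)$. Suppose instead that $p(\lambda j)=p(j)=p<r$.

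\emph{Step 3: few adjoint sections.} Choose $F'\geq0$, divisible by $\lambda$ and supported on the other components of the fibre, such that $H^0(\lambda jP+F')$ generates $\mathcal H_{\lambda j}$. Let $G$ be a general member of this system, and put
\[
\LL=-\lfloor\Delta_1\rfloor+P+\tfrac r\lambda(\lambda jP+F'),\qquad\Xi=\{\Delta_1\}+\tfrac r\lambda G .
\]
By (E), the direct sum of the spaces $U_a=H^0(S_a,\LL\otimes\mathcal J(\Xi|_{S_a}))$ lifts to $W$. Lifts of independent elements are independent over $\kk(s)$, and they are sections of $N+(rj+1)M$ on $L$. A generically finite system whose moving part has degree $d$ has at most $d+r$ independent sections. Hence
\begin{equation}\label{upper}
\sum\nolimits_a\dim U_a\leq2(r+2)^rj^r\delta .
\end{equation}

\emph{Step 4: many adjoint sections.} Take a log resolution $T\to S_a$ on which $R_{\lambda j,a}$ defines a morphism. Let $h:T\to Z$ be its Stein factorization. Then $\dim Z=p$, and the moving part is $h^*P'$ for an ample divisor $P'\geq0$. We have $U_a=H^0(T,\LL_T)$, where
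\[
\LL_T=-\lfloor\Delta_1\rfloor|_T+P|_T+\bigl\lceil K_{T/S_a}-\{\Delta_1\}|_T+\tfrac r\lambda h^*P'\bigr\rceil\geq0 .
\]
In particular $U_a\neq0$. Also $\LL_T\sim_\Q K_T+\Theta+\frac r\lambda h^*P'+(\text{nef and big})$, with $\Theta$ a fractional normal crossing divisor.

Suppose $p>0$, and let $k\geq0$ satisfy $k(\lambda p)^p<P'^p$. Given general points $x_1,\dots,x_k\in Z$, there is an effective $\Gamma_1\sim_\Q P'/\lambda$ with multiplicity $\geq p$ at each of them. Now choose a general $x\in Z$. Elements of $R_{j,a}$ give local coordinates at $x$, and their $\lambda$-th powers are sections of $P'$. Averaging the divisors of such powers gives $\Gamma_2\sim_\Q\frac p\lambda P'$ with an isolated non-klt point at $x$.

Since $p+1\leq r$, Nadel vanishing applies to $\Theta+h^*(\Gamma_1+\Gamma_2)$. It gives an element of $U_a$ which is nonzero on $h^{-1}(x)$ and vanishes on the $k$ general fibres $h^{-1}(x_1),\dots,h^{-1}(x_k)$. So $\dim U_a>k$. Therefore
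\[
\dim R_{\lambda j,a}\leq P'^p+p\leq2(\lambda r)^{r-1}\dim U_a .
\]
The outer inequality also holds for $p=0$. With \eqref{lower} and \eqref{upper} it gives
\[
\lambda\leq4\,r!\,r^{r-1}(r+2)^r\delta<\delta^3 .
\]
This contradiction proves the claim.

It follows that $p(j_0)=r$, as $j_0=\lambda^r$. The lattice $\mathcal H_{j_0}$ is Galois stable. So it is spanned by eigenvectors $s^kf$ with $f\in H^0(L,j_0M)$. Choose $r$ of them whose restrictions to $S_1$ are algebraically independent.
\end{proof}

\section{Approximating the minimum}

Put $c_r=2^{30r^7}$.

\begin{lemma}\label{approx}
Under \eqref{hyp}, for each positive integer $q$ there is a divisor $E$ over $o$ with
\[
e(E)\leq\tfrac14c_rq^r,\qquad a(E)\leq\mu\,e(E)+\frac1{4q}.
\]
\end{lemma}

\begin{proof}
Take $f_1,\dots,f_r$ from Lemma \ref{coord}. Then $[\kk(L):\kk(f)]\leq j_0^r\delta\leq\beta:=2^{8r^6}$. Write
\[
\omega=J\cdot(d\log z\wedge d\log f_1\wedge\dots\wedge d\log f_r)^\ell .
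\]
The logarithmic form has at most simple poles on $L$, lying on the zeros and poles of the $f_j$. By \eqref{hyp}, the zero divisor of $J$ is $\preceq\ell(rj_0+2)H$. Let $\sum_{k\leq d}C_k(f)J^k=0$ be the irreducible relation over $\kk$. Its degree in $f_j$ is at most the degree of the map to $(\PP^1)^r$ given by $J$ and the other $f$'s. So it is at most $\ell(r+2)\beta$.

For $u\in\Q^r$ let $w_u$ be the monomial valuation of $\kk(f)$ with $w_u(z)=1$ and $w_u(f_j)=u_j$. Each extension of $w_u$ to $\kk(L)$ has the form $\ord_E/e(E)$. The logarithmic form has a simple pole along $E$, so $a(E)=\ord_E(J)/\ell$. By the Newton polygon, the least value of $a(E)/e(E)$ among these extensions is
\[
\phi(u)=\frac1\ell\min_{k<d}\frac{w_u(C_k)-w_u(C_d)}{d-k}.
\]
This function is $(r+2)\beta$-Lipschitz in each coordinate. By Lemma \ref{coord}, $\phi(u^0)=\mu$ for some $u^0$.

Put $Q=4(r+1)^2\beta^2q$. By Dirichlet's theorem there are $1\leq e\leq Q^r$ and $u\in\frac1e\mathbb Z^r$ with $|u_j-u^0_j|\leq1/(eQ)$ for all $j$. Let $E$ compute $\phi(u)$. Then
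\[
e(E)\leq e\beta\leq\tfrac14c_rq^r,\qquad a(E)-\mu\,e(E)\leq e\beta\cdot\frac{r(r+2)\beta}{eQ}\leq\frac1{4q}.\qedhere
\]
\end{proof}

Now let $X$ be $1/q$-lc, with $q\geq2$ an integer, and let $X\dashrightarrow Y$ be the fibration of Lemma \ref{small}. A divisor over $X$ is \emph{horizontal} if its valuation is trivial on $\C(Y)$. Let $B$ be $1/l$ times a general member of $|lA|$, for $l$ large and divisible. Then $(X,B)$ is $1/q$-lc. Put
\[
\sigma=\frac1{c_rq^r},\qquad q'=c_rq^{r+1}.
\]
We define $b(P,B)$ as in (F), using the crepant pull-back of $B$.

\begin{lemma}\label{two}
i) $b(P,B)\geq1/q'$ for every divisor $P$ over $Y$.

ii) For every boundary $\Gamma$, all horizontal divisors have positive log discrepancy for $(1-\sigma)B+\sigma\Gamma$.
\end{lemma}

\begin{proof}
i) Extract $P$, take a log resolution of $(X,B)$ mapping to this model of $Y$, and restrict to a very general curve transversal to $P$. The crepant boundary on $L$ is $B|_L-\Lambda\geq-N$. So \eqref{hyp} holds, with $\mu=b(P,B)$ and $a(E)\geq1/q$ for all $E$. Lemma \ref{approx} gives $\mu\,e(E)\geq3/(4q)$, hence $\mu\geq1/q'$.

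ii) Restrict to a very general fibre $L$. Write $\Gamma-B=\frac1\ell\dv\gamma$, with $\ell=qh$ sufficiently divisible. Suppose that some $F$ over $L$ has $a(F,B)\leq\sigma\ord_F(\gamma)/\ell$.

On $L\times\mathbb A^1_z$, let $a_0$ be the log discrepancy for $B|_L-\Lambda+L_o$, where $L_o=\{z=0\}$. Then $a_0(L_o)=0$, and $a_0(E)\geq1/q$ for every other divisor $E$ over $o$. For a general constant $c$ put
\begin{align*}
a(E)&=a_0(E)-\tfrac1\ell\ord_E(\gamma+cz^h),\\
\tilde a(E)&=a_0(E)-\tfrac1\ell\min\{\ord_E\gamma,\ord_Ez^h\}.
\end{align*}
The poles of $\gamma$ are bounded by $\ell B$, so the form defining $a$ satisfies \eqref{hyp}.

On a log resolution of the pencil spanned by $\gamma$ and $z^h$, the moving part $Z$ of the general member is smooth and transversal. So $a/e$ and $\tilde a/e$ have the same minimum $\mu$, and $\ord_EZ\leq\tilde a(E)-\mu\,e(E)$. Since $a=\tilde a-\ord(Z)/\ell$, this gives $\tilde a-\mu e\leq2(a-\mu e)$.

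Consider the valuation $v$ that is monomial along $F$ and $L_o$, with $v(z)=1$ and $v(\gamma)=h$. It shows that $\mu\leq(\sigma-1)/q$. So the divisor $E$ of Lemma \ref{approx} has
\[
\tilde a(E)\leq\frac{(\sigma-1)e(E)}q+\frac1{2q}<0,\qquad a_0(E)\leq\tilde a(E)+\frac{e(E)}q\leq\frac3{4q}.
\]
The second inequality forces $E=L_o$. Then $\tilde a(E)=0$, contradicting the first.
\end{proof}

\section{Descent to the base}

Keep this notation, and suppose that $r<n$. Call a boundary $\Delta$ \emph{good} if all horizontal divisors have positive log discrepancy for it. By Lemma \ref{small}~i), formula (F) applies to the crepant pull-back of a good boundary.

\begin{lemma}\label{base}
There is a $1/q'$-lc Fano variety $Y'$, birational to $Y$, with the following property. For each good $\Delta$ and each divisor $P$ over $Y'$,
\[
0\leq a(P,Y')-b(P,\Delta)\leq\sup\{\ord_P\Gamma':\Gamma'\text{ a boundary on }Y'\}.
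\]
\end{lemma}

\begin{proof}
Choose $Y$ smooth and projective, such that each non-horizontal prime divisor of $X$ lies over a prime divisor of $Y$. Let $\Sigma$ be the sum of the finitely many other prime divisors of $Y$. A function with poles only along $\Sigma$ has no poles on $X$, so $\kappa(\Sigma)=0$. We redefine $\Sigma$ in the same way whenever we pass to a higher model.

Since $A$ is big, there is a klt boundary $B_1$ whose pull-back to the graph contains the pull-back of an effective ample $\Q$-divisor $H_Y$. Apply (F) to $B_1$. The coefficients of $\Theta-H_Y$ are less than $1$. Outside $\Sigma$ they are nonnegative, as one sees by testing on divisors of $X$. Moreover $-K_{\hat Y}-(\Theta-H_Y)$ is nef and big. So, after further blowing up, there is an effective $F$ with support $\Sigma$ and a big klt boundary divisor $\Omega\geq0$ with $K_{\hat Y}+\Omega\sim_\Q F$.

By \cite{BCHM}, $(\hat Y,\Omega)$ has a good minimal model $Y_1$. As $\kappa(F)=0$, the divisor $F$ is contracted. So $Y_1$ is of Fano type, and we let $Y'$ be its anticanonical model. Every prime divisor $P$ of $Y'$ lies under a prime divisor of $X$. Hence $b(P,\Delta)\leq1$ for all good $\Delta$.

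Now apply (F) to $\Delta$ on a model $\rho:\hat Y\to Y'$, and put $G=\Theta+K_{\hat Y/Y'}$. Then $\ord_PG=a(P,Y')-b(P,\Delta)$ for all $P$. Also $-\rho^*K_{Y'}-G$ is nef and $\rho_*G\geq0$. The negativity lemma gives $G\geq0$. For $0<\eta<1$, the divisor $-\rho^*K_{Y'}-(1-\eta)G$ is big, which gives the upper bound. Finally, taking $\Delta=B$ and using Lemma \ref{two}~i) shows that $Y'$ is $1/q'$-lc.
\end{proof}

\section{Completion of the proof of Theorem \ref{B}}\label{end}

\subsection{The assertion}

Put $C_0=2^{300000}$ and $e_n=2^n-n-1$. We prove the following by induction on $n\geq0$.

\smallskip
\emph{Let $X$ be a $1/q$-lc Fano $n$-fold, with $q\geq2$ an integer. There are positive rational weights $w_1,\dots,w_n$ with
\[
1/w_1\cdots w_n\leq C_0^{\,2^n-1}q^{e_n}
\]
and, at a very general point, local coordinates whose monomial valuation $w$ with these weights satisfies $w(\Gamma)\leq1$ for all boundaries $\Gamma$.}

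\smallskip
Counting monomials then gives $(-K_X)^n\leq1/w_1\cdots w_n$.

The plan is to split off fibres whose complexity depends only on their own dimension $r$ (Lemma \ref{small}). The base is again Fano, with $q$ replaced by $c_rq^{r+1}$ (Lemmas \ref{two} and \ref{base}). Since $\log c_r$ is polynomial in $r$, these losses are absorbed by $C_0^{2^r}$.

\subsection{The inductive step}

Put $k=n-r$. Resolve the fibration as $f:W\to Y$, take a very general $x\in W$, and put $y=f(x)$. Let $w'$ be the valuation at $y$ given by the assertion for $(Y',q')$, in coordinates $y_1,\dots,y_k$. Complete these to coordinates at $x$ by functions $z_1,\dots,z_r$.

Let $\tilde w$ be the valuation with weights $w'$ on the $y_j$ and $0$ on the $z_j$. For $k>0$ it is a multiple of a divisorial valuation, lies over $w'$, and has the same log discrepancy as $w'$. For any boundary $\Gamma$, the divisor $\Delta=(1-\sigma)B+\sigma\Gamma$ is good by Lemma \ref{two}~ii). So Lemma \ref{base} gives
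\[
\sigma\,\tilde w(\Gamma)\leq a(w',Y')-b(w',\Delta)\leq1 .
\]
For $k=0$ we have $\tilde w(\Gamma)=0$.

Expand an equation of $l\Gamma$ as $\sum y^\alpha s_\alpha(z)$. A nonzero coefficient $s_\alpha$ with $w'\cdot\alpha$ minimal is a section of $lA$ on the fibre. By Lemma \ref{small}~i), it vanishes to order at most $2^{2r^3}l$ at $x$. So the weights $\frac12\sigma w'$ on the $y_j$ and $2^{-2r^3-1}$ on the $z_j$ give $w(\Gamma)\leq\frac12+\frac12$.

\subsection{The count}

Using $k+e_k=2^k-1$ and $k\leq2^k-1$, we get
\begin{align*}
1/w_1\cdots w_n&\leq2^{n+2r^4}(c_rq^r)^k\,C_0^{\,2^k-1}(c_rq^{r+1})^{e_k}\\
&\leq c_r\,(2c_rC_0)^{2^k-1}\,q^{(r+1)2^k-n-1}.
\end{align*}
The ratio $(30r^7+1)/(2^r-1)$ is largest at $r=10$, where it is less than $300000$. Hence $2c_r\leq C_0^{2^r-1}$. As also $r+1\leq2^r$, the last expression is at most $C_0^{2^n-1}q^{e_n}$. This proves the assertion.

If $X$ is $\epsilon$-lc, take $q=\lfloor1/\epsilon\rfloor+1\leq2/\epsilon$. For $n\geq2$ we have $2^n-1\leq3e_n$, so
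\[
(-K_X)^n\leq(2C_0^3/\epsilon)^{e_n}\leq(C/\epsilon)^{e_n}.
\]

\subsection{Sharpness}

The examples are known; see \cite{Am2,Zo}. Put $u_1=q$ and $u_{j+1}=u_j(u_j+1)$, and let
\[
X=\PP\Bigl(\frac{2u_n}{u_1+1},\dots,\frac{2u_n}{u_{n-1}+1},1,1\Bigr).
\]
The weights have sum $2u_n/q$, and each divides $2u_n$. So $qK_X$ is Cartier and $X$ is $1/q$-lc. Its degree is $2u_n^2/q^{n+1}$. This exceeds $q^{e_n}$, because $u_n\geq q^{2^{n-1}}$. For $q=1$ it exceeds $2^{2^{n-1}}$, because then $u_n\geq2^{2^{n-2}}$. This completes the proof of Theorem \ref{B}.

\end{document}
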